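\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Profinite groups with positive rank gradient are randomly free}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that random elements of a finitely generated profinite group with positive rank gradient almost surely form a basis of a free group. We also prove that a finitely generated residually finite group with positive rank gradient satisfies no coset identity. This answers a question and confirms a conjecture of Nikolov. The method further shows that every finitely generated group with a law has vanishing first $\ell^2$-Betti number.
\end{abstract}

\section{Introduction}

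Write $d(G)$ for the least size of a generating set of a finitely generated group $G$. For profinite groups generation is understood topologically. A \emph{chain} in $G$ is a descending sequence $(H_i)$ of normal subgroups of finite index with trivial intersection, all of them open if $G$ is profinite. By Schreier's inequality the ratios $(d(H_i)-1)/|G:H_i|$ do not increase with $i$, and we put
\[ RG(G,(H_i)):=\lim_{i\to\infty}\frac{d(H_i)-1}{|G:H_i|}, \qquad RG(G):=\inf_H \frac{d(H)-1}{|G:H|}, \]
where $H$ runs over the (open) subgroups of finite index. This is the \emph{rank gradient}, introduced by Lackenby \cite{L}. We have $RG(G)\leq RG(G,(H_i))$, with equality if $G$ is profinite, and $RG(H)=|G:H|\,RG(G)$ for $H$ as above.

There are three degrees to which a nontrivial word $w$ in the free group $F_k$ on $x_1,\ldots,x_k$ may hold in $G$. It is a \emph{law} if it vanishes on $G^k$. It is a \emph{coset identity} if it vanishes on $g_1H\times\cdots\times g_kH$ for some $g_i\in G$ and some (open) normal subgroup $H$ of finite index. For profinite $G$, it is a \emph{probabilistic identity} if it vanishes on a subset of $G^k$ of positive Haar measure. Each condition implies the next. A profinite group without probabilistic identities is called \emph{randomly free}.

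An abstract group with positive rank gradient can be torsion, as shown by Osin \cite{O} and Schlage-Puchta \cite{SP}. On the profinite side, Nikolov \cite[Theorem 1]{N} proved that positive rank gradient excludes laws. For pro-$p$ groups he also excluded coset identities and obtained a dense free subgroup \cite[Theorem 4]{N}. He asked whether every profinite group with positive rank gradient has a nonabelian free subgroup \cite[Question 2]{N}. Random freeness was proved by Larsen and Shalev \cite{LS} for groups with infinitely many non-isomorphic nonabelian upper composition factors, and by Kionke, Otmen, Toti, Vannacci and Weigel \cite{KOTVW} for large pro-$p$ groups. The latter authors asked whether it holds for all pro-$p$ groups with positive rank gradient \cite[Problem 4.10]{KOTVW}.

Our main theorem answers both questions.

\begin{thm}\label{main}
Every finitely generated profinite group $G$ with $RG(G)>0$ is randomly free. Thus for each $k\geq 1$ almost every $k$-tuple in $G$ is a basis of an abstract free group.
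\end{thm}

We can also allow constants. An element $w$ of the abstract free product $G*F_k$ defines a continuous map $G^k\to G$, and we denote by $Z_w$ the preimage of $1$.

\begin{thm}\label{mixed}
A finitely generated profinite group $G$ with $RG(G)>0$ has a largest finite normal subgroup $\Delta$. If $w\in G*F_k$ has nontrivial image in $(G/\Delta)*F_k$, then $Z_w$ has measure zero.
\end{thm}

Theorem \ref{main} is the case $w\in F_k$. The condition on $w$ is the best possible: any other $w$ takes its values in the finite set $\Delta$, so $Z_w$ is open and has positive measure unless it is empty.

The generating tuples of a profinite group may form a null set, so dense free subgroups need a separate argument.

\begin{thm}\label{dense}
A finitely generated profinite group $G$ with $RG(G)>0$ has a dense free subgroup of rank $k$ for every $k>d(G)$. It has one of rank $d(G)$ if and only if some generating set of size $d(G)$ contains an element of infinite order.
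\end{thm}

The last condition holds for pro-$p$ groups by Theorem \ref{main}. We do not know whether it always holds.

For abstract groups, Nikolov \cite[Conjecture 1]{N} conjectured that a finitely generated residually finite group with a law cannot have positive rank gradient. We prove this for every chain, and for coset identities in place of laws.

\begin{thm}\label{residual}
Let $\Gamma$ be a finitely generated group with a chain $(H_i)$ such that $RG(\Gamma,(H_i))>0$. Then $\Gamma$ satisfies no coset identity.
\end{thm}

Outside residually finite groups the role of the rank gradient is played by cost, see \cite{G1}, \cite{AN}, and by the first $\ell^2$-Betti number $\beta_1^{(2)}$. A group has \emph{fixed price one} if all its essentially free probability measure preserving actions have cost one.

\begin{thm}\label{cost}
Let $\Gamma$ be a finitely generated group.

1. Suppose that $\Gamma$ satisfies a coset identity and has, for every $n$, an amenable subgroup with at least $n$ elements. Then $\Gamma$ has fixed price one.

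2. If $\Gamma$ satisfies a law, then $\beta_1^{(2)}(\Gamma)=0$.
\end{thm}

The hypothesis on subgroups in part 1 holds whenever $\Gamma$ does not have finite exponent. We have not been able to remove it. For free Burnside groups, part 2 is due to Feldkamp and Kionke \cite{FK} when the exponent is a large prime. Donoso-Echenique and Silva \cite{DS} extended this to all large odd exponents, by showing that these groups have cost one.

A question of Thom, recorded as \cite[Question 1]{N}, asks whether the profinite completion $\hat\Gamma$ of every non-amenable residually finite group $\Gamma$ has a nonabelian free subgroup. We do not settle it, but we obtain the following case.

\begin{cor}
Let $\Gamma$ be an infinite finitely generated residually finite group. If $\Gamma$ has positive rank gradient along some chain, or does not have fixed price one, then $\hat\Gamma$ has a nonabelian free subgroup.
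\end{cor}

Otherwise the closed sets $Z_w$ with $1\neq w\in F_2$ cover $\hat\Gamma^2$. By Baire's theorem $\hat\Gamma$, and hence $\Gamma$, then satisfies a coset identity. (This argument is due to L\'evai and Pyber, see \cite{N}.) This contradicts Theorem \ref{residual} in the first case. In the second it contradicts Theorem \ref{cost}, since $\Gamma$ does not have finite exponent by the solution of the restricted Burnside problem \cite{Z}.

Unlike the proofs in \cite{N}, the proofs of Theorems \ref{main}--\ref{cost} use neither the classification of finite simple groups nor Lie methods. We consider the elements which can be adjoined to a given subgroup at arbitrarily small cost. They form a subgroup $A$, and the main point is that alternating products of elements outside $A$ with generic elements of $A$ never lie in $A$. We call such subgroups \emph{fine}. Positive rank gradient ensures that $A$ is proper when we start from a cyclic subgroup.

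Several ingredients have precedents. Working relative to an infinite cyclic subgroup was used by Thom \cite{T} to prove fixed price one for non-torsion unitarizable groups. The case $m=1$ of our Lemma \ref{sample} is a form of a familiar cost argument, see \cite{G1} and the rewiring method of \cite{AGN}. Its counterpart for cocycles is found in \cite{PT} and \cite{Go}. The random sampling in the general case is modelled on the argument of Katz and Trevisan \cite{KT} for locally decodable codes. The word ``fine'' is borrowed from Bowditch \cite{Bo}, and a similar local finiteness condition enters the definition of hyperbolically embedded subgroups \cite{DGO}.

\section{Proofs}

Groups act on sets on the right. Subgroups of profinite groups are not assumed to be closed, and $\langle S\rangle$ is the abstract subgroup generated by $S$. A sequence in a group \emph{tends to infinity} if it takes each value only finitely often.

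We fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$ and write $\Gamma^*$ for the ultrapower of a group $\Gamma$. It contains $\Gamma$ as the constant sequences. A coset identity of $\Gamma$ with respect to $H$ is a coset identity of $\Gamma^*$ with respect to $H^*$.

\subsection{Fine subgroups}

We say that a subgroup $A$ of $\Gamma$ is \emph{fine} if for all $m\geq 0$ and all $h_0,\ldots,h_m\in\Gamma\setminus A$ there is a finite set $S\subseteq A$ such that
\begin{equation}\label{fine}
h_0a_1h_1\cdots a_mh_m\notin A \quad\text{for all } a_1,\ldots,a_m\in A\setminus S.
\end{equation}

\begin{prop}\label{basic}
Let $A$ be an infinite proper fine subgroup of $\Gamma$.

1. The group $A\cap h^{-1}Ah$ is finite for every $h\notin A$, and $|\Gamma:A|$ is infinite.

2. The elements of $\Gamma$ with finite conjugacy class form a finite subgroup, which is the largest finite normal subgroup of $\Gamma$.

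3. The group $\Gamma$ satisfies no coset identity.
\end{prop}

\textbf{Proof:} 1. By (\ref{fine}) only finitely many $a\in A$ satisfy $hah^{-1}\in A$. If $|\Gamma:A|$ were finite, then $A\cap h^{-1}Ah$ would have finite index in the infinite group $A$.

2. These elements form a normal subgroup $\Delta$ which contains every finite normal subgroup. For $c\in\Delta$ the centralizer $C_A(c)$ is infinite and lies in $A\cap c^{-1}Ac$, so $c\in A$. By normality $\Delta\leq A\cap h^{-1}Ah$ for any $h\notin A$, so $\Delta$ is finite.

3. Let $w=x_{i_0}^{e_0}\cdots x_{i_m}^{e_m}\in F_k$ be a reduced word with $e_j=\pm1$. Let $H$ be normal of finite index and let $g_1,\ldots,g_k\in\Gamma$. Part 1 gives $H\not\leq A$, so we can pick $h_i\in g_iH\setminus A$. Let $S$ be the set given by (\ref{fine}) for $h_{i_0}^{e_0},\ldots,h_{i_m}^{e_m}$.

As $A\cap H$ is infinite, we can choose in it, one at a time, elements $a_{i,e}$ ($1\leq i\leq k$, $e=\pm1$) such that $a_{i,e}^{-1}a_{i',e'}\notin S$ whenever $(i,e)\neq(i',e')$. Put $y_i=a_{i,1}h_ia_{i,-1}^{-1}\in g_iH$. Then $y_i^e=a_{i,e}h_i^ea_{i,-e}^{-1}$ for $e=\pm 1$, and so
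\[ w(y_1,\ldots,y_k)\in A\,h_{i_0}^{e_0}b_1h_{i_1}^{e_1}\cdots b_mh_{i_m}^{e_m}A, \qquad b_j=a_{i_{j-1},-e_{j-1}}^{-1}a_{i_j,e_j}. \]
Since $w$ is reduced, $(i_{j-1},-e_{j-1})\neq(i_j,e_j)$ and hence $b_j\notin S$. Therefore $w(y_1,\ldots,y_k)$ is outside $A$, and in particular it is not $1$. $\square$

To recognise fine subgroups we look at elements with many factorizations of the same shape. Let $m\geq1$ and $h,h_1,\ldots,h_m\in\Gamma$. Given factorizations indexed by $t$,
\begin{equation}\label{fact}
h=a_{t,1}h_1a_{t,2}h_2\cdots a_{t,m}h_ma_{t,m+1},
\end{equation}
we define their \emph{prefixes} to be $p_{t,j}=a_{t,1}h_1\cdots h_{j-1}a_{t,j}$ for $j=1,\ldots,m$.

\begin{prop}\label{criterion}
Let $A\leq\Gamma$. Assume that $h\in A$ whenever there are factorizations (\ref{fact}), for $t\in\mathbb N$, such that all $a_{t,j}$ lie in $A$ and each of the $m$ sequences $(p_{t,j})_t$ tends to infinity. Then $A$ is fine.
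\end{prop}

\textbf{Proof:} By a \emph{violation of length $m$} we mean elements $h_0,\ldots,h_m\notin A$ together with $m$ sequences $(a_{t,j})_t$ in $A$, each tending to infinity, such that $h_0a_{t,1}h_1\cdots a_{t,m}h_m\in A$ for all $t$. If $A$ is not fine then a violation exists: choose the tuples $(a_{t,1},\ldots,a_{t,m})$ successively, each avoiding all entries of the earlier ones.

Take a violation of minimal length $m$. Then $m\geq1$, and (\ref{fact}) holds with $h=h_0^{-1}$ and suitable $a_{t,m+1}\in A$. As $h\notin A$, some sequence $(p_{t,j})_t$ does not tend to infinity. After passing to a subsequence it has a constant value $p$. Here $j\geq2$, because $p_{t,1}=a_{t,1}$. For all $t$ we now have
\[ p^{-1}a_{t,1}h_1\cdots a_{t,j-1}h_{j-1}=a_{t,j}^{-1}\in A. \]
If $p\notin A$, this is a violation of length $j-1$. If $p\in A$, then deleting the factor $p^{-1}a_{t,1}$ leaves a violation of length $j-2$. Both contradict the minimality of $m$. $\square$

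\subsection{Graphings}

The following setting covers both rank gradient and cost. A \emph{free $\Gamma$-space} is a $\Gamma$-set $X$ with an invariant Boolean algebra $\mathcal B$ of subsets and an invariant finitely additive probability measure $\mu$ on $\mathcal B$, subject to the following condition.

(F) For each $g\in\Gamma\setminus\{1\}$ there is a finite partition of $X$ into members of $\mathcal B$ such that $x$ and $xg$ lie in different parts for all $x\in X$.

A \emph{graphing} is a finite list $\Phi$ of pairs $(B_j,g_j)\in\mathcal B\times\Gamma$, and its cost is $c(\Phi)=\sum_j\mu(B_j)$. Its \emph{graph} has vertex set $X$ and, for each $j$ and each $x\in B_j$, an edge from $x$ to $xg_j$. Paths may traverse edges in either direction.

Let $C\leq\Gamma$. We say that $\Phi$ \emph{spans $g$ over $C$} if every $x\in X$ is joined to $xg$ by a path made of edges of $\Phi$ and steps $y\mapsto yc$ with $c\in C$. Define
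\[ \ell_C(g)=\inf\{c(\Phi)\ |\ \Phi\text{ spans $g$ over $C$}\}. \]
It is immediate that $0\leq\ell_C\leq1$, that $\ell_C$ vanishes on $C$, and that
\begin{equation}\label{sub}
\ell_C(g^{-1})=\ell_C(g),\qquad \ell_C(gh)\leq\ell_C(g)+\ell_C(h).
\end{equation}

\begin{lemma}\label{sample}
Suppose that (\ref{fact}) holds for $t=1,\ldots,N$ and that $p_{t,j}\neq p_{t',j'}$ whenever $t\neq t'$. Then for every $0<\delta<1$
\[ \ell_C(h)\leq m\delta+(1-\delta^m)^N+\sum_{t,j}\ell_C(a_{t,j}). \]
\end{lemma}

\textbf{Proof:} Apply (F) to $p^{-1}p'$ for all pairs of distinct prefixes $p,p'$ and take a common refinement. We obtain a finite partition of $X$ in which $xp$ and $xp'$ always lie in different parts. Select each part independently with probability $\delta$, and let $B$ be the union of the selected parts. Put
\[ E=X\setminus\bigcup_{t=1}^N\bigcap_{j=1}^m Bp_{t,j}^{-1}\in\mathcal B. \]
Fix $x\in X$. For each $t$, the event that $xp_{t,1},\ldots,xp_{t,m}$ all lie in $B$ has probability at least $\delta^m$. These $N$ events depend on disjoint sets of parts, so they are independent. Hence $x\in E$ with probability at most $(1-\delta^m)^N$. There are only finitely many possibilities for $B$, so we may integrate this bound over $x$. The expectation of $\mu(B)$ is $\delta$, and so some choice of $B$ gives
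\[ m\mu(B)+\mu(E)\leq m\delta+(1-\delta^m)^N. \]

Let $\Phi$ consist of $(B,h_1),\ldots,(B,h_m)$ and $(E,h)$, together with arbitrary graphings spanning the elements $a_{t,j}$ over $C$. If $x\in E$ then $x$ is adjacent to $xh$. Otherwise there is $t$ with $xp_{t,j}\in B$ for all $j$, and any two consecutive terms of
\[ x,\ xp_{t,1},\ xp_{t,1}h_1,\ xp_{t,2},\ \ldots,\ xp_{t,m},\ xp_{t,m}h_m,\ xh \]
are joined by a path of the required kind. So $\Phi$ spans $h$ over $C$. $\square$

\begin{prop}\label{kernel}
Fix a free $\Gamma$-space.

1. For any sequence $(C_n)$ of subgroups of $\Gamma$, the set
\[ A=\{(g_n)\in\Gamma^*\ |\ \lim\nolimits_\omega\ell_{C_n}(g_n)=0\} \]
is a fine subgroup of $\Gamma^*$. It is infinite if $|C_n|\geq n$ for all $n$.

2. For any $C\leq\Gamma$, the set $A_C=\{g\in\Gamma\ |\ \ell_C(g)=0\}$ is a fine subgroup of $\Gamma$ containing $C$.
\end{prop}

\textbf{Proof:} 1. Write $\ell((g_n))=\lim_\omega\ell_{C_n}(g_n)$. By (\ref{sub}) the set $A$ is a subgroup. It contains the ultraproduct of the $C_n$, which is infinite if $|C_n|\geq n$.

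Suppose that $h\in\Gamma^*$ has factorizations as in Proposition \ref{criterion}, and let $N\in\mathbb N$. As the prefixes tend to infinity, we can choose $N$ values of $t$ whose sets of prefixes are pairwise disjoint. This situation is described by finitely many equations and inequations in $\Gamma^*$, so it persists in the $n$-th coordinate for $\omega$-almost all $n$. Applying Lemma \ref{sample} in these coordinates and taking the limit gives $\ell(h)\leq m\delta+(1-\delta^m)^N$. Letting first $N\to\infty$ and then $\delta\to0$ we get $h\in A$. By Proposition \ref{criterion} the subgroup $A$ is fine.

2. Take $C_n=C$ for all $n$. Then $A_C=A\cap\Gamma$, and (\ref{fine}) for $A$ implies (\ref{fine}) for $A_C$. $\square$

\subsection{Proof of Theorem \ref{residual}}\label{rg}

In this subsection $\Gamma$ is a finitely generated group, \emph{abstract or profinite}, with a chain $(H_i)$, and $R=RG(\Gamma,(H_i))$. Let $X=\Gamma$, with $\Gamma$ acting by right multiplication. Let $\mathcal B$ consist of the sets which are unions of cosets of some $H_i$, and give each coset of $H_i$ the measure $|\Gamma:H_i|^{-1}$. Condition (F) holds for $g\neq 1$ with the partition into cosets of any $H_i$ not containing $g$. The functions $\ell_C$ refer to this free $\Gamma$-space.

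\begin{lemma}\label{rank}
If $s_1,\ldots,s_d$ generate $\Gamma$ and $z\in\Gamma$, then $R\leq\sum_{j=1}^d\ell_{\langle z\rangle}(s_j)$.
\end{lemma}

\textbf{Proof:} Let $\Phi$ span every $s_j$ over $\langle z\rangle$. It suffices to show $R\leq c(\Phi)$. Choose $H=H_i$ such that all sets occurring in $\Phi$ are unions of cosets of $H$, and put $n=|\Gamma:H|$. Let $Y$ be the graph of $\Phi$ with the pair $(\Gamma,z)$ added. Then $H$ acts freely on $Y$ by left multiplication, and the quotient $\bar Y$ has $n$ vertices and $n(c(\Phi)+1)$ edges.

The component $Y_0$ of $1$ contains $\Lambda=\langle s_1,\ldots,s_d\rangle$. Since $H\Lambda=\Gamma$, the graph $\bar Y$ is connected, and its fundamental group is free of rank $nc(\Phi)+1$. The map $Y_0\to\bar Y$ is a regular covering whose deck group is the stabilizer $K$ of $Y_0$ in $H$. So $K$ is generated by $nc(\Phi)+1$ elements. Finally, $K$ contains $H\cap\Lambda$, which equals $H$ in the abstract case and is dense in $H$ in the profinite case. Hence $R\leq(d(H)-1)/n\leq c(\Phi)$. $\square$

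\begin{lemma}\label{exponent}
If the orders of the elements of $\Gamma$ are bounded, then $R\leq0$.
\end{lemma}

\textbf{Proof:} Let $e$ be a bound. Fix $i$ and let $s_1,\ldots,s_d$ generate $H_i$, where $d=d(H_i)$. Choose a later term $H$ of the chain which meets every $\langle s_j\rangle$ trivially, and put $n=|H_i:H|$. Consider the Cayley graph of $H_i/H$ with edges labelled by $s_1,\ldots,s_d$. The closed paths at the base vertex spell out precisely the elements of $H\cap\langle s_1,\ldots,s_d\rangle$, a subgroup which is equal to $H$ or dense in it.

The edges labelled $s_j$ form at least $n/e$ disjoint cycles. The length of each cycle is the order of $s_j$, so it spells out $1$. Deleting one edge from each of these cycles, for every $j$, therefore keeps the graph connected and does not change the set of elements spelled out by closed paths. At most $nd(1-1/e)$ edges remain, whence
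\[ d(H)-1\leq nd(1-1/e)-n\leq n(1-1/e)(d-1). \]
Thus $R\leq(1-1/e)(d(H_i)-1)/|\Gamma:H_i|$. Letting $i\to\infty$ gives $R\leq(1-1/e)R$. $\square$

Now assume $R>0$ and fix generators $s_1,\ldots,s_d$ of $\Gamma$. By Lemma \ref{exponent} there are cyclic subgroups $C_n\leq\Gamma$ with $|C_n|\geq n$. Let $A$ be the infinite fine subgroup of $\Gamma^*$ given by Proposition \ref{kernel}. Lemma \ref{rank} gives $\sum_j\lim_\omega\ell_{C_n}(s_j)\geq R>0$, so some $s_j$ lies outside $A$. By Proposition \ref{basic} the group $\Gamma^*$ satisfies no coset identity, and therefore neither does $\Gamma$. This proves Theorem \ref{residual}, together with the same statement for profinite groups. $\square$

\subsection{Proof of Theorems \ref{main} and \ref{mixed}}

Let $G$ be a finitely generated profinite group with $RG(G)>0$. We fix a chain $(H_i)$ in $G$ and use the free $G$-space of \S\ref{rg}. Its measure extends to the Haar measure, which we also denote by $\mu$.

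\begin{prop}\label{borel}
The group $G$ has an element of infinite order. For any such element $z$, the group $A=A_{\langle z\rangle}$ is an infinite proper fine subgroup of $G$ and a Borel set.
\end{prop}

\textbf{Proof:} If $G$ were torsion, then by Baire's theorem one of the closed sets $\{x\ |\ x^n=1\}$ would contain a coset of an open normal subgroup. This is a coset identity, which we excluded in \S\ref{rg}.

The subgroup $A$ is infinite and fine by Proposition \ref{kernel}, and proper by Lemma \ref{rank}. To see that it is Borel we show that $U_\epsilon=\{g\ |\ \ell_{\langle z\rangle}(g)<\epsilon\}$ is a countable union of compact sets for every $\epsilon>0$.

Fix $L\in\mathbb N$ and $B_1,\ldots,B_r\in\mathcal B$ with $\sum_j\mu(B_j)<\epsilon$. There are countably many such choices. Let $T$ be the set of $(g,g_1,\ldots,g_r)\in G^{r+1}$ such that every $x\in G$ is joined to $xg$ by a path of length at most $L$ in the graph of
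\[ (G,z),(B_1,g_1),\ldots,(B_r,g_r). \]
A path starting at a given $x$ is specified by saying which pair is used at each step and in which direction. There are finitely many specifications of length at most $L$. For each of them, the condition that the path exists and ends at $xg$ is closed, because the $B_j$ are closed. Intersecting over all $x$ we see that $T$ is closed, so its projection to the first coordinate is a compact subset of $U_\epsilon$.

These compact sets cover $U_\epsilon$. Indeed, the graph of any graphing is invariant under left multiplication by some $H_i$. So if it joins every $x$ to $xg$, then it does so by paths of bounded length. $\square$

\begin{lemma}\label{null}
Let $A$ be as in Proposition \ref{borel}. Then $\mu(A)=0$. If $c\in G$ has infinite conjugacy class, then $P=\{r\in G\ |\ r^{-1}cr\in A\}$ has measure zero.
\end{lemma}

\textbf{Proof:} By Proposition \ref{basic} there are $t_1,t_2,\ldots\in G$ such that the cosets $At_i$ are distinct. This gives $\mu(A)=0$.

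The set $P$ is Borel and $Pt_i=\{r\ |\ r^{-1}cr\in t_i^{-1}At_i\}$. For $i\neq j$ the group $t_i^{-1}At_i\cap t_j^{-1}At_j$ is finite by Proposition \ref{basic}. So $Pt_i\cap Pt_j$ lies in finitely many cosets of $C_G(c)$, which is a closed subgroup of infinite index. The infinitely many sets $Pt_i$ therefore have equal measures and null pairwise intersections. Hence $\mu(P)=0$. $\square$

We now prove Theorem \ref{mixed}. By Propositions \ref{borel} and \ref{basic}, $G$ has a largest finite normal subgroup $\Delta$. An open subgroup of $G$ meeting $\Delta$ trivially is isomorphic to an open subgroup of $G/\Delta$, so $RG(G/\Delta)>0$. The projection $G^k\to(G/\Delta)^k$ preserves Haar measure and takes solutions of $w=1$ to solutions of its image. We may therefore assume $\Delta=1$. Every nontrivial conjugacy class of $G$ is then infinite, by Proposition \ref{basic}.

Write the nontrivial element $w\in G*F_k$ as
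\[ w=c_0x_{i_1}^{e_1}c_1\cdots x_{i_m}^{e_m}c_m,\qquad c_j\in G,\quad e_j=\pm1, \]
where $c_j\neq1$ whenever $0<j<m$ and $(i_j,-e_j)=(i_{j+1},e_{j+1})$. If $m=0$ then $Z_w$ is empty, so let $m\geq1$.

Take $z$ and $A$ from Proposition \ref{borel}. Let $r_{i,e}$ ($1\leq i\leq k$, $e=\pm1$) be independent Haar-random elements of $G$. For $t\in\mathbb N$ let $\mathbf y_t\in G^k$ have $i$-th coordinate $r_{i,1}z^tr_{i,-1}^{-1}$. Each $\mathbf y_t$ is Haar distributed in $G^k$, and
\[ w(\mathbf y_t)=h_0z^{e_1t}h_1\cdots z^{e_mt}h_m, \]
where the elements
\[ h_0=c_0r_{i_1,e_1},\qquad h_j=r_{i_j,-e_j}^{-1}c_jr_{i_{j+1},e_{j+1}}\quad(0<j<m),\qquad h_m=r_{i_m,-e_m}^{-1}c_m \]
do not depend on $t$. Each $h_j$ is either Haar distributed or a conjugate of $c_j\neq1$ by a Haar-random element. By Lemma \ref{null}, almost surely none of them lies in $A$. In that case (\ref{fine}) gives $w(\mathbf y_t)\notin A$ for all large $t$, because $z^t$ and $z^{-t}$ lie in $A$ and tend to infinity. By dominated convergence
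\[ \mu(Z_w)=\mathbb P\big(w(\mathbf y_t)=1\big)\longrightarrow0\quad\text{as } t\to\infty. \]
The left side does not depend on $t$, so it is zero. This proves Theorem \ref{mixed}. Since $F_k$ is countable, Theorem \ref{main} follows. $\square$

\subsection{Proof of Theorem \ref{dense}}

We show that if $G$ has a generating tuple $(z,s_2,\ldots,s_k)$ with $z$ of infinite order, then it has a dense free subgroup of rank $k$. The converse is clear, and by Proposition \ref{borel} such a tuple exists for every $k>d(G)$.

Let $A=A_{\langle z\rangle}$ and let $Z$ be the closure of $\langle z\rangle$. For $y\in Z$ we have $\langle z\rangle\leq A\cap y^{-1}Ay$, so $Z\leq A$ by Proposition \ref{basic}. By Lemma \ref{rank} some $s_j$ lies outside $A$. After multiplying by $s_j$ those $s_i$ which lie in $A$, we may assume that $s_2,\ldots,s_k\notin A$.

Choose independent Haar-random elements $\lambda\in\hat{\mathbb Z}^\times$ and $a_{i,e}\in Z$ ($2\leq i\leq k$, $e=\pm1$), and put
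\[ y_1=z^\lambda,\qquad y_i=a_{i,1}s_ia_{i,-1}^{-1}\quad(2\leq i\leq k). \]
The element $y_1$ generates $Z$ topologically. So it has infinite order, and $y_1,\ldots,y_k$ generate $G$. It remains to show that $w(y_1,\ldots,y_k)\neq1$ almost surely, for each reduced word $w$ which is not a power of $x_1$. Write
\[ w=x_1^{n_0}x_{i_0}^{e_0}x_1^{n_1}x_{i_1}^{e_1}\cdots x_1^{n_m}x_{i_m}^{e_m}x_1^{n_{m+1}},\qquad i_j\geq2,\quad e_j=\pm1,\quad n_j\in\mathbb Z. \]
Then
\[ w(y_1,\ldots,y_k)\in A\,s_{i_0}^{e_0}b_1s_{i_1}^{e_1}\cdots b_ms_{i_m}^{e_m}A,\qquad b_j=a_{i_{j-1},-e_{j-1}}^{-1}z^{\lambda n_j}a_{i_j,e_j}\in Z. \]
If $(i_{j-1},-e_{j-1})\neq(i_j,e_j)$, then $b_j$ is Haar distributed in the infinite group $Z$. Otherwise $n_j\neq0$ and $b_j=(z^{n_j})^\lambda$. The closure of $\langle z^{n_j}\rangle$ has cyclic quotients of arbitrarily large order $q$, and the image of $b_j$ in such a quotient is uniformly distributed over its $\varphi(q)$ generators. In both cases $b_j$ almost surely avoids any given finite set. By (\ref{fine}) we have $w(y_1,\ldots,y_k)\notin A$ almost surely. $\square$

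\subsection{Proof of Theorem \ref{cost}: Cost}

Take an essentially free measure preserving action of $\Gamma$ on a standard probability space $(X,\mu)$. After discarding an invariant null set we may assume that it is free. A Borel graph of degree at most $2$ has a proper Borel colouring with $3$ colours \cite[Proposition 4.6]{KST}. So (F) holds, and $X$ with its Borel sets is a free $\Gamma$-space.

Let $s_1,\ldots,s_d$ generate $\Gamma$ and choose amenable subgroups $C_n$ with $|C_n|\geq n$. The subgroup $A\leq\Gamma^*$ of Proposition \ref{kernel} is infinite and fine. Since $\Gamma^*$ satisfies a coset identity, Proposition \ref{basic} forces $A=\Gamma^*$. So for every $\epsilon>0$ there are $n$ and a graphing $\Phi$ of cost less than $\epsilon$ which spans all $s_j$ over $C_n$. The orbit relation of $\Gamma$ is generated by $\Phi$ and the orbit relation of $C_n$. The latter is hyperfinite by the Ornstein--Weiss theorem \cite{OW}, so it has cost at most $1$. Hence the action of $\Gamma$ has cost at most $1+\epsilon$. A free action of an infinite group has cost at least $1$, see \cite{G1}, and part 1 follows. $\square$

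\subsection{Proof of Theorem \ref{cost}: The first $\ell^2$-Betti number}

Let $\Gamma$ be an infinite group with a finite symmetric generating set $S$. A function $f:\Gamma\to\mathbb R$ is \emph{harmonic} if each $f(x)$ is the average of $f(xs)$ over $s\in S$. It has \emph{finite energy} if $\sum_{x,s}|f(xs)-f(x)|^2<\infty$. We use three known facts.

B1. If $\Gamma$ has fixed price one, then $\beta_1^{(2)}(\Gamma)=0$ \cite[Corollaire 3.23]{G2}.

B2. For non-amenable $\Gamma$ the following are equivalent \cite{BV}: $\beta_1^{(2)}(\Gamma)=0$; $H^1(\Gamma,\ell^2\Gamma)=0$; every harmonic function of finite energy is constant. Here $\ell^2\Gamma$ is the left regular representation.

B3. For non-amenable $\Gamma$ the operator $|S|^{-1}\sum_{s\in S}s$ on $\ell^2\Gamma$ has norm $\rho<1$ \cite{K}. Consequently a product of $n$ independent uniform elements of $S$ takes each value with probability at most $\rho^n$. Also there is a constant $\kappa$ with $\|\xi\|^2\leq\kappa\sum_{s\in S}\|s\xi-\xi\|^2$ for all $\xi\in\ell^2\Gamma$.

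Now let $\Gamma$ be finitely generated and satisfy a law. By part 1 and B1 we may assume that all amenable subgroups of $\Gamma$ have order at most $M$ for some integer $M$, and we argue by induction on $M$. Finite groups have $\beta_1^{(2)}=0$, and this covers $M=1$. So let $\Gamma$ be infinite. All its infinite subgroups are non-amenable, and all its elements have order at most $M$.

\subsubsection{Case 1: some $z\neq1$ has infinite centralizer.}

The centralizer is not locally finite, so it has an infinite finitely generated subgroup $C$ containing $z$. The group $\bar C=C/\langle z\rangle$ is infinite and satisfies a law, and its amenable subgroups have order at most $M/2$. By induction and B2 we have $H^1(\bar C,\ell^2\bar C)=0$. As $\langle z\rangle$ is finite, $H^1(\langle z\rangle,\ell^2C)=0$ and the $z$-fixed vectors in $\ell^2C$ form a copy of $\ell^2\bar C$. The inflation-restriction sequence now gives $H^1(C,\ell^2C)=0$.

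Let $b:\Gamma\to\ell^2\Gamma$ be a cocycle, so that $b(gh)=b(g)+gb(h)$. As a $C$-module, $\ell^2\Gamma$ is an orthogonal sum of copies of $\ell^2C$. Each component of $b|_C$ has the form $c\mapsto c\xi_i-\xi_i$, and B3 for $C$ shows that $\sum_i\|\xi_i\|^2<\infty$. So $b|_C$ is a coboundary. After subtracting a coboundary from $b$, the subgroup $A=\{g\in\Gamma\ |\ b(g)=0\}$ contains $C$.

Suppose that $h$ has factorizations as in Proposition \ref{criterion}. Then $b(h)=\sum_{j=1}^mp_{t,j}b(h_j)$ for all $t$. The right side converges weakly to $0$, since the prefixes tend to infinity. So $h\in A$, and therefore $A$ is fine. It is infinite and $\Gamma$ satisfies a law, so $A=\Gamma$ by Proposition \ref{basic}. Thus $H^1(\Gamma,\ell^2\Gamma)=0$, and B2 applies.

\subsubsection{Case 2: every $z\neq1$ has finite centralizer.}

These centralizers have order at most $M$. Let $f$ be harmonic of finite energy, and put $\phi(x)=\max_{s\in S}|f(xs)-f(x)|$, so that $\phi\in\ell^2\Gamma$. Let $u_j=s_1\cdots s_j$ and $v_j=s'_1\cdots s'_j$, where all $s_i$ and $s_i'$ are independent and uniform in $S$.

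Fix $n$, put $a=u_nv_n^{-1}$, and let $o\leq M$ be the order of $a$. Since $a^iu_n=a^{i+1}v_n$, the sum $\sum_{i=0}^{o-1}\big(f(a^iu_n)-f(a^iv_n)\big)$ telescopes to $0$. We isolate the term $i=0$ and estimate the others along the paths from $a^i$ to $a^iu_n$ and to $a^iv_n$. This gives
\begin{equation}\label{cycle}
|f(u_n)-f(v_n)|\leq\sum_{i=1}^{M}\sum_{j=0}^{n-1}\mathbf 1_{\{a^i\neq1\}}\big(\phi(a^iu_j)+\phi(a^iv_j)\big).
\end{equation}

Fix $i$, $j$ and $x\in\Gamma$, and condition on $s_1,\ldots,s_n$. If $a^i\neq1$ and $a^iu_j=x$, then $a$ centralizes the nontrivial element $xu_j^{-1}$. This leaves at most $M$ possibilities for $v_n=a^{-1}u_n$. By B3 we get $\mathbb P(a^i\neq1,\ a^iu_j=x)\leq M\rho^n$, and the Cauchy--Schwarz inequality gives
\[ \mathbb E\big[\mathbf 1_{\{a^i\neq1\}}\phi(a^iu_j)\big]\leq\Big(\sum_{x\in\Gamma}M\rho^n\phi(x)^2\Big)^{1/2}=(M\rho^n)^{1/2}\|\phi\|. \]
Conditioning on $s_1',\ldots,s_n'$ gives the same bound with $v_j$ in place of $u_j$. So by (\ref{cycle})
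\[ \mathbb E|f(u_n)-f(v_n)|\leq2Mn(M\rho^n)^{1/2}\|\phi\|\longrightarrow0\quad\text{as } n\to\infty. \]

As $f$ is harmonic, for $j\leq n$ the conditional expectation of $f(u_n)-f(v_n)$ given $u_j$ is $f(u_j)-f(1)$. Hence $\mathbb E|f(u_j)-f(1)|\leq\mathbb E|f(u_n)-f(v_n)|$ for all $n\geq j$, and the left side must vanish. Every element of $\Gamma$ is a value of some $u_j$ with positive probability, so $f$ is constant. By B2 we have $\beta_1^{(2)}(\Gamma)=0$, which completes the proof of Theorem \ref{cost}. $\square$

\end{document}
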